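\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\wt}{\widetilde}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}
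\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Block Fisher--Hartwig determinants]{Block Toeplitz determinants\\ with Fisher--Hartwig singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the matrix-valued versions of the Fisher--Hartwig and Basor--Tracy conjectures. The symbol may have any finite number of zeros, integrable poles and jumps, with complex exponents, and is smooth otherwise. The constants are Fredholm determinants; we characterise their vanishing and show that it does not occur for positive symbols. The proof expands the matrix-valued problem in scalar hypergeometric polynomials, with a length that does not depend on the order of the determinant.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Szeg\H o's limit theorem for Toeplitz determinants $D_n(\phi)$ has been extended in two directions, which have been slow to meet. One leads to matrix-valued symbols. Widom \cite{W76} proved that if $\phi$ is smooth and invertible on the unit circle, and $\det\phi$ has winding number zero, then $D_n(\phi)$ divided by the $n$-th power of the geometric mean of $\det\phi$ converges. The other leads to scalar symbols with zeros, poles and jumps. Fisher and Hartwig \cite{FH} predicted that each singularity contributes a power of $n$. This was established in increasing generality by Widom \cite{W73}, Basor \cite{B78}, B\"ottcher and Silbermann \cite{BS85} and Ehrhardt \cite{E01}. Basor and Tracy \cite{BT} saw that several terms of equal size can compete, and their amended conjecture was proved by Deift, Its and Krasovsky \cite{DIK}.

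For symbols that are both matrix-valued and singular, the strongest result known to us is due to Basor, Ehrhardt and Virtanen \cite{BEV}. It confirms a formula proposed in \cite{AEFQ} and treats invertible symbols with jumps, in the range where a single term dominates. We know of no general result for zeros and poles, and of no block analogue of the Basor--Tracy formula. In this paper we supply both. We consider symbols which, near each singular point $\tau$, are diagonal matrices with entries
\[
(1-z/\tau)^{\ga}(1-\tau/z)^{\de},\qquad \re(\ga+\de)>-1,
\]
multiplied on either side by arbitrary smooth invertible matrices. Theorem~\ref{thm:main} states that
\[
D_n(\phi)=\sum_{\rho}\mu_\rho^n\,n^{\Omega_\rho}\bigl(E_\rho+O(n^{-\varepsilon})\bigr).
\]
The finite sum runs over the optimal choices $\rho$ of the exponents, and $\Omega_\rho$ is the sum of the products $\ga\de$ over all singular points and all diagonal entries.

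Our method is related to an idea of Koelink, Rom\'an and Zudilin \cite{KRZ}. Their matrix-valued Gegenbauer weight has the form $LTL^t$, where $L$ and $L^{-1}$ are polynomial and $T$ is a diagonal matrix of scalar Gegenbauer weights. They show that the matrix-valued orthogonal polynomials are combinations of scalar ones in which the number of terms is bounded independently of the degree, and they suggest this as a route to asymptotics of the polynomials. We use a similar reduction to scalar weights, on the circle and for determinants. Two observations make it general enough. First, after adding an identity block, every symbol in our class becomes $A\La B$ with $A$, $B$ smooth and each diagonal entry of $\La$ a single classical weight. Second, when $A$ and $B$ are not polynomial, bounded length is replaced by uniform rapid decay, which serves equally well.

Section~\ref{sec:symbols} collects the scalar formulas and puts the symbol in the form $A\La B$. Section~\ref{sec:expansion} contains the expansion, and the asymptotic formula is derived from it in Section~\ref{sec:asymptotics}. In Section~\ref{sec:constant} we decide when the constants vanish and evaluate them in a noncommutative example. Positive symbols are the subject of Section~\ref{sec:positive}, and Section~\ref{sec:discussion} records what remains open.

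Several of our tools are borrowed. The comparison of a Toeplitz matrix with a product of Toeplitz matrices, up to corrections at the two ends, goes back to Widom \cite{W76}. Trading smoothness for polynomial weights is the device of Ehrhardt and Silbermann \cite{ES}, \cite{E01}. Identity \eqref{eq:displacement} is a form of the Gohberg--Semencul formula \cite{GS}, and corner perturbations of scalar Fisher--Hartwig matrices were studied in \cite{BFGM}. No asymptotic theorem on singular symbols is used beyond the exact product \eqref{eq:pure}.

\section{Fisher--Hartwig symbols}\label{sec:symbols}

We first recall the scalar objects and then turn to matrices.

A function $f$ on the unit circle, with Fourier coefficients $f[k]$, is identified with the doubly infinite block matrix $(f[j-k])_{j,k\in\Z}$. Let $P_n$, $P_+$ and $P_-$ be the projections onto the indices in $I_n=\{0,\dots,n-1\}$, onto $k\ge0$ and onto $k<0$. Put
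\[
T_n(f)=P_nfP_n,\qquad T(f)=P_+fP_+,\qquad D_n(f)=\det T_n(f).
\]
We write $\wt f(z)=f(1/z)$ and $\jp k=1+|k|$. The reflection $U\colon k\mapsto n-1-k$ satisfies $UfU=\wt f$.

The pure singularity is
\[
\la_{\ga,\de}(z)=(1-z)^\ga(1-1/z)^\de=|1-z|^{2\al}e^{i\be(\theta-\pi)},\qquad z=e^{i\theta},\ 0<\theta<2\pi,
\]
where $\al=\frac12(\ga+\de)$ and $\be=\frac12(\ga-\de)$. We always assume $\re\al>-\frac12$. Its coefficients are
\[
\la[k]=\frac{(-1)^k\,\Ga(1+\ga+\de)}{\Ga(1+\ga-k)\,\Ga(1+\de+k)}.
\]
We call $\la=\la_{\ga,\de}$ \emph{nondegenerate} if neither $\ga$ nor $\de$ is a negative integer. In that case the associated biorthogonal polynomials \cite{A82} are
\[
u_n(z)=\frac{n!}{(1+\de)_n}\sum_{k=0}^n\frac{(\ga)_k\,(1+\de)_{n-k}}{k!\,(n-k)!}\,z^k .
\]
For $\ga=1+\de$ these are the Gegenbauer polynomials in trigonometric form. The Pfaff--Saalsch\"utz summation \cite[Thm.~2.2.6]{AAR} gives
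\begin{equation}\label{eq:saal}
\begin{split}
(\la u_n)[j]&=\la[j]\;{}_3F_2\!\left(\genfrac{}{}{0pt}{}{-n,\ \ga,\ -\de-j}{1+\ga-j,\ -n-\de};1\right)\\
&=\frac{(-1)^j(1-j)_n\,\Ga(1+\ga+\de+n)}{(1+\de)_n\,\Ga(1+\ga+n-j)\,\Ga(1+\de+j)},
\end{split}
\end{equation}
first for generic parameters and then by continuity. This vanishes for $1\le j\le n$. Since $u_n[0]=1$, we have $D_{n+1}(\la)=h_nD_n(\la)$, where
\[
h_n=(\la u_n)[0]=\frac{n!\,\Ga(1+\ga+\de+n)}{\Ga(1+\ga+n)\,\Ga(1+\de+n)}=1+O(n^{-1}).
\]
Hence $D_n(\la)\neq0$, and we recover the formula of \cite{BS85},
\begin{equation}\label{eq:pure}
\begin{gathered}
D_n(\la)=\prod_{k<n}h_k=c(\ga,\de)\,n^{\ga\de}\bigl(1+O(n^{-1})\bigr),\\
c(\ga,\de)=\frac{G(1+\ga)\,G(1+\de)}{G(1+\ga+\de)},
\end{gathered}
\end{equation}
with $G$ the Barnes function.

For Laurent series $f$ and $g$ we say that $f\simeq g$ \emph{near} $k_0$ if $f[k]=g[k]\bigl(1+O(\jp{k-k_0}/n)\bigr)$ for $|k-k_0|\le n/2$. Powers of $1-z$ are expanded in $z$ and powers of $1-1/z$ in $1/z$. Put $\kappa_n=n^{2\be-1}\,\Ga(1+\de)/\Ga(\ga)$. Applying $\Ga(x+a)/\Ga(x+b)=x^{a-b}(1+O(1/x))$ to the explicit coefficients above, we find
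\begin{equation}\label{eq:ends}
\begin{aligned}
u_n&\simeq(1-z)^{-\ga}, & \la u_n&\simeq(1-1/z)^{\de} &&\text{near }0,\\
u_n&\simeq\kappa_nz^n(1-1/z)^{-1-\de}, & \la u_n&\simeq-\kappa_nz^{n+1}(1-z)^{\ga-1} &&\text{near }n.
\end{aligned}
\end{equation}
Moreover, all coefficients of $u_n$ and $\la u_n$ are bounded by a fixed power of $n$. These estimates are locally uniform in nondegenerate $(\ga,\de)$.

\medskip
Now let $\phi$ be an $N\times N$ matrix function which is $C^\infty$ and invertible outside a finite set. We call $\phi$ a \emph{Fisher--Hartwig symbol} if near each point $\tau$ of this set
\begin{equation}\label{eq:local}
\phi(z)=A_\tau(z)\,\diag\bigl(\la_{\ga^{(1)},\de^{(1)}}(z/\tau),\dots,\la_{\ga^{(N)},\de^{(N)}}(z/\tau)\bigr)\,B_\tau(z),
\end{equation}
with $A_\tau$, $B_\tau$ smooth and invertible near $\tau$. For instance, by the Smith normal form, every real-analytic $\phi$ with $\det\phi\not\equiv0$ is of this type. We list the triples $(\tau_j,\ga_j,\de_j)$, $1\le j\le m$, coming from all points and all diagonal entries, leaving out those with $\ga=\de=0$. The $\tau_j$ need not be distinct. We assume $m\ge1$, since otherwise Widom's theorem applies.

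By a \emph{loop} we mean a smooth invertible matrix function $B$ on the circle whose determinant has winding number zero. Its geometric mean is $\mu(B)=\exp\bigl((\log\det B)[0]\bigr)$. A \emph{representation} of $\phi$ is a triple $\rho=(A,\La,B)$, with loops $A$ and $B$, such that
\begin{equation}\label{eq:rep}
\phi\oplus\Id=A\La B,\qquad \La=\diag(\la_1,\dots,\la_m,1,\dots,1),\quad \la_j(z)=\la_{\ga_j,\de_j}(z/\tau_j).
\end{equation}
The identity block may have any size, and it does not affect $D_n$. We set
\[
\mu_\rho=\mu(A)\mu(B),\qquad \Omega_\rho=\sum_{j=1}^m\ga_j\de_j=\sum_{j=1}^m(\al_j^2-\be_j^2).
\]

\begin{lemma}\label{lem:global}
A Fisher--Hartwig symbol has a representation, after $(\ga_1,\de_1)$ is replaced by $(\ga_1+k,\de_1-k)$ for a suitable $k\in\Z$.
\end{lemma}

\begin{proof}
Take matrices of size $N+m$. Near a singular point $\tau$, the entries $\la_j$ with $\tau_j\ne\tau$ are smooth and nonzero. Hence \eqref{eq:local} and a permutation give $\phi\oplus\Id=A'_\tau\La B'_\tau$ with smooth invertible germs $A'_\tau$, $B'_\tau$. As the general linear group is connected, there is a loop $B$ which agrees with $B'_\tau$ near each $\tau$; the winding number can be corrected on one arc between singular points. Then $A=(\phi\oplus\Id)B^{-1}\La^{-1}$ agrees with $A'_\tau$ near $\tau$, so it is smooth and invertible everywhere. Finally,
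\begin{equation}\label{eq:shift}
\la_{\ga+k,\de-k}(z)=(-z)^k\la_{\ga,\de}(z)
\end{equation}
lets us move the winding number of $\det A$ into $\la_1$.
\end{proof}

By \eqref{eq:shift}, every $(k_1,\dots,k_m)\in\Z^m$ with sum zero produces a new representation $\rho'$, a \emph{shift} of $\rho$. It has $\be_j+k_j$ in place of $\be_j$, and the $j$-th column of $A$ is multiplied by $(-z/\tau_j)^{-k_j}$. Thus
\begin{equation}\label{eq:shiftdata}
\mu_{\rho'}=\mu_\rho\prod_j\tau_j^{k_j},\qquad \Omega_{\rho'}=\Omega_\rho-\sum_jk_j(2\be_j+k_j).
\end{equation}
Write $b_j=\re\be_j$. We call $\rho$ \emph{minimal} if it minimises $\sum_jb_j^2$ among its shifts, that is, if it maximises $\re\Omega_\rho$. Minimal shifts clearly exist.

\begin{lemma}\label{lem:minimal}
A representation is minimal if and only if $\max b_j-\min b_j\le1$. In this case put $b=\frac12(\max b_j+\min b_j)$ and $J_\pm=\{j: b_j=b\pm\frac12\}$. The minimal shifts are those with $k_j=-1$ on a subset of $J_+$, with $k_j=1$ on a subset of $J_-$ of the same size, and with $k_j=0$ elsewhere.
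\end{lemma}

\begin{proof}
If $b_i-b_j>1$, the shift with $k_i=-1$ and $k_j=1$ lowers the sum. Otherwise a shift changes the sum by $\sum_jk_j\bigl(k_j+2(b_j-b)\bigr)$. Each term is nonnegative, and vanishes exactly in the cases listed.
\end{proof}

\section{The expansion of the matrix-valued problem\\ in scalar polynomials}\label{sec:expansion}

Our goal in this section is an exact formula for $D_n(A\La B)$ whose ingredients are the polynomials $u_n$ and corrections concentrated at the two ends of $I_n$. Let $\La$ be as in \eqref{eq:rep}, with nondegenerate entries. Let $K_n$ be the inverse of $T_n(\La)$, extended by zero to $\Z\times\Z$, and put
\[
S_n=\La-\La K_n\La,\qquad
\cG_n=\begin{pmatrix}\La K_n&S_n\\-K_n&K_n\La\end{pmatrix}.
\]
Note that $P_nS_n=S_nP_n=0$. We regard $\cG_n$ as a matrix-valued kernel $\cG_n(j,k)$ on $\Z\times\Z$.

Split $\La=\La_-\La_+$, where $\La_+$ has the entries $(1-z/\tau_j)^{\ga_j}$ and $\La_-$ the entries $(1-\tau_j/z)^{\de_j}$, followed by ones. We treat $\La_\pm^{\pm1}$ as one-sided series with coefficients of polynomial growth. The limit of $\cG_n$ at the left end will be
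\begin{equation}\label{eq:G}
\cG=\begin{pmatrix}\La_-P_+\La_-^{-1}&\La_-P_-\La_+\\-\La_+^{-1}P_+\La_-^{-1}&\La_+^{-1}P_+\La_+\end{pmatrix}.
\end{equation}
Each entry of $\cG$ is a finite sum. It is a polynomial in the $\ga_j$ and $\de_j$, and grows at most polynomially in its indices.

\begin{lemma}\label{lem:kernel}
There are an integer $p$, and sequences of column vectors $\ba_i$ and row vectors $\bb_i$ \textup($1\le i\le m$\textup) of polynomial growth, all independent of $n$, such that for all $j,k\in\Z$
\begin{align}
\cG_n(j,k)&=\cG(j,k)+O\bigl(n^{-1}\jp j^p\jp k^p\bigr),\label{eq:same}\\
\cG_n(n-1-j,k)&=\sum_{i=1}^m\tau_i^{-n}n^{2\be_i-1}\Bigl(\ba_i[j]\,\bb_i[k]+O\bigl(n^{-1}\jp j^p\jp k^p\bigr)\Bigr).\label{eq:cross}
\end{align}
The estimates are locally uniform in the exponents, and $\ba_i$, $\bb_i$ depend continuously on them.
\end{lemma}

\begin{proof}
As $\La$ is diagonal, we may treat its entries one at a time. Replacing $z$ by $z/\tau$ multiplies all kernels by $\tau^{k-j}$, so we take $\La=\la=\la_{\ga,\de}$.

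Write $u=u_n$, let $v$ be the same polynomial with $\ga$ and $\de$ interchanged, and let $f^*(z)=z^nf(1/z)$. By \eqref{eq:saal}, bordering a matrix by its first or by its last row and column gives
\[
K_{n+1}(j,k)=K_n(j-1,k-1)+\frac{u[j]\,v[k]}{h_n}=K_n(j,k)+\frac{v^*[j]\,u^*[k]}{h_n}.
\]
Put $\col f=(\la f,-f)^t$ and $\row f=(f,-\wt\la f)$. Since $\la$ commutes with translations,
\begin{multline}\label{eq:displacement}
h_n\bigl(\cG_n(j,k)-\cG_n(j-1,k-1)\bigr)\\
=(\col u)[j]\,(\row v)[k]-(\col v^*)[j]\,(\row u^*)[k].
\end{multline}
We also have boundary values. The first column of $\cG_n(j,k)$ vanishes for $k\notin I_n$. For $k\in I_n$ the second column is $(0,1)^t$ if $j=k$, and zero otherwise.

By \eqref{eq:displacement}, each entry of $K_n$ is a sum of at most $n$ terms of polynomial size in $n$. The coefficients of $\la$ are bounded, so $\cG_n$ is bounded by a power of $n$. Therefore \eqref{eq:same} and \eqref{eq:cross} hold for $\max(|j|,|k|)>n/8$ once $p$ is large, and we may assume $|j|,|k|\le n/8$. In this range an entry $1$ of $\La$ satisfies \eqref{eq:same} exactly and contributes nothing to \eqref{eq:cross}. For the other entries, we reach a boundary value after at most $\jp k$ applications of \eqref{eq:displacement}, and all indices stay in the range of \eqref{eq:ends}. We use $z$ as the generating variable for the first index and $w$ for the second.

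Suppose that both indices are near $0$. By \eqref{eq:ends},
\[
\col u\simeq\bigl(\La_-(z),\,-\La_+(z)^{-1}\bigr)^t,\qquad
\row v\simeq\bigl(\La_-(1/w)^{-1},\,-\La_+(1/w)\bigr).
\]
The second product in \eqref{eq:displacement} is $O(n^{-2\re\be-1}n^{2\re\be-1})=O(n^{-2})$, times a polynomial in the indices. The product of the two limiting vectors is $\cG(j,k)-\cG(j-1,k-1)$, because translating $P_\pm$ by one step changes it by the projection onto the index $0$. Since $\cG$ has the same boundary values as $\cG_n$, summation proves \eqref{eq:same}.

Suppose that the first index is near $n$ and the second near $0$. Put
\begin{align*}
\ba(z)&=-\bigl(z^n(1-z)^{\ga-1},\ z^{n-1}(1-1/z)^{-1-\de}\bigr)^t,\\
\bb(w)&=\bigl((1-w)^{-1-\de},\ w^{-1}(1-1/w)^{\ga-1}\bigr).
\end{align*}
Now \eqref{eq:ends} gives
\[
\col u\simeq\kappa_nz\,\ba,\quad \col v^*\simeq(z-1)\,\ba,\quad
\row v\simeq(1-w)\,\bb,\quad \row u^*\simeq\kappa_n\bb.
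\]
The main term on the right of \eqref{eq:displacement} thus has the generating function
\[
\kappa_n\bigl(z(1-w)-(z-1)\bigr)\ba(z)\bb(w)=\kappa_n(1-zw)\,\ba(z)\bb(w).
\]
This is the diagonal difference of the kernel $\kappa_n\ba[j]\,\bb[k]$. The first component of $\bb[k]$ vanishes for $k<0$ and the second for $k\ge0$, so the boundary values agree again. As $\ba[n-1-j]$ does not depend on $n$, summation proves \eqref{eq:cross}.
\end{proof}

The kernel $U\cG_nU$ belongs to $\wt\La$, whose parameters are $(\tau_j^{-1},\de_j,\ga_j)$. So Lemma~\ref{lem:kernel} also describes $\cG_n(n-1-j,n-1-k)$ and $\cG_n(j,n-1-k)$. In the latter case the factors are $\tau_i^{n}n^{-2\be_i-1}$.

Next we deal with the loops. Call a loop \emph{one-sided} if it and its inverse have only nonnegative, or only nonpositive, Fourier modes. Loops of a given size form a connected group. By Birkhoff's theorem \cite[Ch.~8]{PS}, those near the identity are products of two one-sided loops. We may therefore fix factorisations
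\[
A=A_1\cdots A_r,\qquad B=B_1\cdots B_r
\]
into one-sided loops. Define $X_n$, $Y_n$, $X$ and $Y$ by
\begin{equation}\label{eq:XY}
\begin{aligned}
P_n+X_n&=T_n(A_r^{-1})\cdots T_n(A_1^{-1})\,A, & P_n+Y_n&=B\,T_n(B_r^{-1})\cdots T_n(B_1^{-1}),\\
P_++X&=T(A_r^{-1})\cdots T(A_1^{-1})\,A, & P_++Y&=B\,T(B_r^{-1})\cdots T(B_1^{-1}).
\end{aligned}
\end{equation}
Let $\wt X$ and $\wt Y$ be formed in the same way from the $\wt A_i$ and $\wt B_i$. A kernel is \emph{rapidly decreasing} if it is $O(\jp j^{-q}\jp k^{-q})$ for every $q$. A sequence of kernels is \emph{negligible} if it is $O(n^{-q}\jp j^{-q}\jp k^{-q})$ for every $q$. Both properties survive multiplication by smooth functions and by projections, and the second survives conjugation by $U$.

\begin{lemma}\label{lem:edge}
The kernels $X$, $Y$, $\wt X$, $\wt Y$ are rapidly decreasing, and up to negligible terms
\[
X_n=P_nX+UP_n\wt XU,\qquad Y_n=YP_n+U\wt YP_nU.
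\]
\end{lemma}

\begin{proof}
By transposition it suffices to treat $Y$. For $r=1$ we have $Y=-BP_-B^{-1}P_+$. This is rapidly decreasing, because the Hankel matrix $P_-B^{-1}P_+$ is. The formula for $Y_n$ is then exact, since $P_n=\Id-P_--UP_-U$.

For $r>1$, let $Y'$ belong to $B_1$ and $Y''$ to $B_2\cdots B_r$. Then
\[
Y=Y'+B_1Y''\,T(B_1^{-1}),\qquad Y_n=Y_n'+B_1Y_n''\,T_n(B_1^{-1}).
\]
As $Y''$ and $\wt Y''$ are rapidly decreasing, their products with $P_+-P_n$ are negligible. The claim follows by induction.
\end{proof}

\begin{prop}\label{prop:exact}
For all $n\ge1$ we have
\begin{gather*}
D_n(A\La B)=\mu(A)^n\mu(B)^n\,D_n(\La)\,\det(\Id+\cM_n),\\
\text{where}\quad
\cM_n=\begin{pmatrix}X_n&0\\0&P_n\end{pmatrix}\cG_n\begin{pmatrix}P_n&0\\0&Y_n\end{pmatrix}.
\end{gather*}
\end{prop}

\begin{proof}
The matrices $T_n(A_i^{-1})$ are block triangular with determinant $\mu(A_i)^{-n}$, and similarly for the $B_i$. By \eqref{eq:XY}, the matrix $Z=(P_n+X_n)\La(P_n+Y_n)$ therefore has determinant $\mu(A)^{-n}\mu(B)^{-n}D_n(A\La B)$. Write $T=T_n(\La)$ and insert $\La=\La K_nTK_n\La+S_n$. This gives
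\[
Z=(\Id+X_n\La K_n)\,T\,(\Id+K_n\La Y_n)+X_nS_nY_n.
\]
On the other hand,
\[
\Id+\cM_n=\begin{pmatrix}\Id+X_n\La K_n&X_nS_nY_n\\-K_n&\Id+K_n\La Y_n\end{pmatrix}.
\]
Adding the first block column, multiplied on the right by $T(\Id+K_n\La Y_n)$, to the second turns the latter into $(Z,0)^t$. Hence $\det(\Id+\cM_n)=\det Z/\det T$.
\end{proof}

\begin{remark}
Suppose that the factors $A_i$, $B_i$ and their inverses are Laurent polynomials. Then $X_n$ and $Y_n$ have a bounded number of nonzero entries, and $\det(\Id+\cM_n)$ reduces to a determinant whose size does not depend on $n$. By \eqref{eq:displacement}, its entries are sums of boundedly many terms formed from the scalar polynomials. This is the counterpart on the circle of the expansion in \cite{KRZ}.
\end{remark}

\section{Asymptotics of block Toeplitz determinants}\label{sec:asymptotics}

We begin with the constants. For a representation $\rho=(A,\La,B)$, degenerate or not, put
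\[
\cM=\begin{pmatrix}X&0\\0&P_+\end{pmatrix}\cG\begin{pmatrix}P_+&0\\0&Y\end{pmatrix}.
\]
Choose $p$ with $\cG(j,k)=O(\jp j^p\jp k^p)$, take $q\ge p+2$, and conjugate $\cM$ by the diagonal matrix
\begin{equation}\label{eq:weight}
\diag\bigl(\jp j^{q},\jp j^{-q}\bigr)_{j\ge0}.
\end{equation}
Since $X$ and $Y$ are rapidly decreasing, the entries become $O(\jp j^{-2}\jp k^{-2})$. The sum of their absolute values dominates the trace norm, so the Fredholm determinant
\[
\cE(A,\La,B)=\det(\Id+\cM)
\]
exists. It is the limit of its finite sections, hence independent of $q$, and it is holomorphic in the exponents. Using the reflected factorisations for $\wt A$ and $\wt B$, we define
\begin{equation}\label{eq:E}
E_\rho=\cE(A,\La,B)\;\cE(\wt A,\wt\La,\wt B)\,\prod_{j=1}^mc(\ga_j,\de_j).
\end{equation}

\begin{thm}\label{thm:main}
Let $\phi$ be a Fisher--Hartwig symbol, and let $\cR$ be the set of minimal shifts of one of its representations. There is an $\varepsilon>0$ such that, as $n\to\infty$,
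\begin{equation}\label{eq:main}
D_n(\phi)=\sum_{\rho\in\cR}\mu_\rho^n\,n^{\Omega_\rho}\bigl(E_\rho+O(n^{-\varepsilon})\bigr).
\end{equation}
In particular, if a representation $\rho$ satisfies $|\re(\be_i-\be_j)|<1$ for all $i,j$, then
\[
D_n(\phi)=\mu_\rho^n\;n^{\sum_j(\al_j^2-\be_j^2)}\bigl(E_\rho+O(n^{-\varepsilon})\bigr).
\]
\end{thm}

Note that $|\mu_\rho|$ and $\re\Omega_\rho$ are the same for all $\rho\in\cR$. The condition on the $\be_j$ also compares different diagonal entries at the same point. Thus, in contrast with the scalar case, a single singular point can give several terms.

\begin{proof}
Fix $\rho_0=(A,\La,B)\in\cR$. We prove the formula for the symbol $A\La B$, and let the $\al_j$ and $\im\be_j$ vary while $A$, $B$, $\tau_j$ and $b_j=\re\be_j$ stay fixed.

\emph{Step 1: the form of the expansion.} Assume that the entries of $\La$ are nondegenerate. Call $i\in I_n$ \emph{left}, with label $i$, if $i<n/2$. Otherwise call it \emph{right}, with label $n-1-i$. By Lemma~\ref{lem:edge}, up to negligible terms, the left rows of $X_n$ are those of $X$ and the right rows are those of $U\wt XU$. The same holds for the columns of $Y_n$. Negligible terms remain negligible in $\cM_n$, because $\cG_n$ is bounded by a power of $n$.

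Conjugate $\cM_n$ by the weight \eqref{eq:weight}, applied to the labels, with $q$ large. Order the indices as left and right, and extend the matrix by zero to all labels $j\ge0$. Lemma~\ref{lem:kernel} and its reflection give
\begin{equation}\label{eq:blocks}
\cM_n=\begin{pmatrix}\cM+O(n^{-1})&\sum_i\eta_i\bigl(F_i'+O(n^{-1})\bigr)\\[3pt]
\sum_i\xi_i\bigl(F_i+O(n^{-1})\bigr)&\wt\cM+O(n^{-1})\end{pmatrix},
\end{equation}
where
\[
\xi_i=\tau_i^{-n}n^{2\be_i-1},\qquad \eta_i=\tau_i^{n}n^{-2\be_i-1}.
\]
Here $\wt\cM$ belongs to $(\wt A,\wt\La,\wt B)$, and $F_i$, $F_i'$ are operators of rank at most one that do not depend on $n$. The errors are measured in the trace norm. Indeed, entrywise they are $O(n^{-1}\jp j^{-2}\jp k^{-2})$, and restricting the main terms to labels below $n/2$ costs another $O(n^{-1})$.

Take $b$ and $J_\pm$ from Lemma~\ref{lem:minimal}. Multiplying the lower left block by $n^{-2b}$ and the upper right block by $n^{2b}$ does not change $\det(\Id+\cM_n)$. We have
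\[
|n^{-2b}\xi_i|=n^{2(b_i-b)-1},\qquad |n^{2b}\eta_i|=n^{2(b-b_i)-1}.
\]
The first quantity is $1$ for $i\in J_+$ and the second is $1$ for $i\in J_-$. All others are $O(n^{-\varepsilon})$ for some $\varepsilon\in(0,1]$ depending only on the $b_i$. Fredholm determinants are Lipschitz on bounded sets of trace class operators, so
\[
\det(\Id+\cM_n)=\det\begin{pmatrix}\Id+\cM&n^{2b}\sum_{i\in J_-}\eta_iF_i'\\[3pt]
n^{-2b}\sum_{i\in J_+}\xi_iF_i&\Id+\wt\cM\end{pmatrix}+O(n^{-\varepsilon}).
\]
By the rank condition, the last determinant has degree at most one in each $\xi_i$ and each $\eta_i$. It is invariant under $(\xi,\eta)\mapsto(t\xi,t^{-1}\eta)$. So it is a linear combination of the monomials
\[
\prod_{i\in I}\xi_i\prod_{i\in I'}\eta_i,\qquad I\subset J_+,\quad I'\subset J_-,\quad |I|=|I'|,
\]
with constant term $\cE(A,\La,B)\,\cE(\wt A,\wt\La,\wt B)$. By Lemma~\ref{lem:minimal} and \eqref{eq:shiftdata}, these monomials are exactly the quotients $\mu_\rho^nn^{\Omega_\rho}/(\mu_{\rho_0}^nn^{\Omega_{\rho_0}})$ with $\rho\in\cR$. Proposition~\ref{prop:exact} and \eqref{eq:pure} now yield
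\begin{equation}\label{eq:prelim}
D_n(A\La B)=\sum_{\rho\in\cR}\mu_\rho^n\,n^{\Omega_\rho}\bigl(C_\rho+O(n^{-\varepsilon})\bigr),\qquad C_{\rho_0}=E_{\rho_0}.
\end{equation}
The $C_\rho$ are continuous, and the error is locally uniform, in the $\al_j$ and $\im\be_j$, as long as $\rho_0$ stays nondegenerate.

\emph{Step 2: the other coefficients.} Suppose that the $\im\be_j$ are linearly independent over $\mathbb Q$ and that no $\ga_j$ or $\de_j$ is real. Then every $\rho\in\cR$ is nondegenerate, and the numbers $\im\Omega_\rho$ are distinct by \eqref{eq:shiftdata}.

The coefficients in \eqref{eq:prelim} are then unique. To see this, suppose that $\sum_\rho c_\rho\omega_\rho^nn^{it_\rho}\to0$, with $|\omega_\rho|=1$ and distinct real $t_\rho$. Divide by one of the sequences $\omega_\rho^nn^{it_\rho}$ and take logarithmic means. Since $\sum_n\omega^nn^{it-1}$ has bounded partial sums for $|\omega|=1$ and $t\ne0$, we get $c_\rho=0$.

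Applying Step 1 with $\rho$ in the role of $\rho_0$ therefore shows that $C_\rho=E_\rho$. The parameters considered are dense, so by continuity \eqref{eq:main} holds whenever $\rho_0$ is nondegenerate.

\emph{Step 3: degenerate exponents.} Replace each $\al_j$ by $\al_j+t$. For a small $t_0>0$, the representation $\rho_0$ is nondegenerate when $0<|t|\le t_0$. The function
\[
\mu_{\rho_0}^{-n}\,n^{-\Omega_{\rho_0}}\Bigl(D_n(A\La B)-\sum_{\rho\in\cR}\mu_\rho^nn^{\Omega_\rho}E_\rho\Bigr)
\]
is holomorphic for $|t|\le t_0$, and it is $O(n^{-\varepsilon})$ uniformly on $|t|=t_0$. By the maximum principle, the same bound holds at $t=0$.
\end{proof}

\begin{remark}\label{rem:jordan}
The one-term formula extends to Jordan blocks, which produce logarithmic singularities. Let $\La$ be block diagonal with blocks $\la_{\ga,\de}(z/\tau)$, where $\ga$ and $\de$ are commuting matrices with one eigenvalue each. Assume that these eigenvalues are nondegenerate and satisfy $|\re(\be_i-\be_j)|<1$.

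The kernel $\cG_n$ of a block is obtained by substituting the matrices in the scalar kernel, which is holomorphic in $(\ga,\de)$. Cauchy's estimates on a small polydisc preserve \eqref{eq:same}, and bound the left side of \eqref{eq:cross} with the loss of an arbitrarily small power of $n$. So the rescaled off-diagonal blocks in \eqref{eq:blocks} are still $O(n^{-\varepsilon})$. By simultaneous triangularisation, $D_n(\La)$ is a product of scalar determinants. The second formula of Theorem~\ref{thm:main} follows, with the eigenvalues counted according to multiplicity.
\end{remark}

\section{Zeros and values of the constants}\label{sec:constant}

The Barnes factor $c(\ga,\de)$ in \eqref{eq:E} vanishes exactly in the degenerate case. The other two factors vanish when a homogeneous Riemann--Hilbert problem is solvable.

\begin{thm}\label{thm:vanish}
We have $\cE(A,\La,B)=0$ if and only if there is a smooth vector function $g\neq0$ on the circle such that
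\begin{equation}\label{eq:RH}
P_-\bigl(B^{-1}\La_+^{-1}g\bigr)=0\qquad\text{and}\qquad P_+\bigl(A\La_-g\bigr)=0.
\end{equation}
\end{thm}

The conditions say that $f_+=B^{-1}\La_+^{-1}g$ is analytic inside the circle, while $f_-=A\La_-g$ is analytic outside and vanishes at infinity. Away from the singular points $f_-=A\La Bf_+$, and the smoothness of $g$ prescribes the behaviour at these points. For $\La=\Id$ the theorem reduces to Widom's condition that $T(AB)$ has a kernel.

\begin{proof}
Sequences which decrease rapidly at one given end and grow polynomially at the other form an algebra under convolution. This justifies the products below. The determinant vanishes if and only if $\Id+\cM$ has a null vector $(x,y)\ne0$ in the weighted space given by \eqref{eq:weight}, where we take $q$ large. The first equation for a null vector shows that $x$ lies in the range of $X$, so $x$ decreases rapidly. Hence
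\begin{equation}\label{eq:g}
g=P_+\La_-^{-1}x+P_-\La_+Yy
\end{equation}
is smooth. By \eqref{eq:G}, the two equations read
\begin{equation}\label{eq:null}
x+X\La_-g=0,\qquad y+\La_+^{-1}P_+\bigl(\La_+Yy-\La_-^{-1}x\bigr)=0.
\end{equation}
From $P_+\La_-P_-=0$ and \eqref{eq:g} we get $x=P_+\La_-g$. So \eqref{eq:null} is equivalent to
\begin{equation}\label{eq:null2}
(P_++X)\La_-g=0,\qquad (P_++Y)y=\La_+^{-1}g.
\end{equation}
The Toeplitz operators in \eqref{eq:XY} are invertible on one-sided sequences of polynomial growth. Thus \eqref{eq:null2} implies \eqref{eq:RH}. It also shows that $g$ determines $x$ and $y$, so that $g\neq0$.

Conversely, let $g$ satisfy \eqref{eq:RH}, and put
\[
x=P_+\La_-g,\qquad y=T(B_1)\cdots T(B_r)\,B^{-1}\La_+^{-1}g.
\]
Then \eqref{eq:null2} holds. The sequence $x$ decreases rapidly, and $y$ obeys the same polynomial bound as the coefficients of $\La_+^{-1}$. Furthermore, $P_+\La_-^{-1}x=P_+g$ and $P_-\La_+Yy=P_-(g-\La_+y)=P_-g$, which is \eqref{eq:g}. Hence $(x,y)$ is a nonzero null vector.
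\end{proof}

In the scalar case the constant is a product of elementary factors. The simplest nontrivial matrix-valued example shows what takes their place. Let $\ga$, $\de$ and $\tau$ now denote the diagonal matrices of the parameters of $\La$, with $\ga=\de=0$ and $\tau=1$ at the entries equal to $1$.

\begin{prop}\label{prop:example}
Let $A=\Id-C'/z$ and $B=\Id-Cz$, where the matrices $C$ and $C'$ have spectral radius less than $1$. Then $\mu_\rho=1$ and
\begin{gather*}
E_\rho=\det\Bigl(\sum_{i\ge0}C^iFF'C'^{\,i}\Bigr)\prod_{j=1}^mc(\ga_j,\de_j),\\
\text{where}\quad
F=\sum_{k\ge0}C^k\tau^k\frac{(\de)_k}{k!},\qquad F'=\sum_{k\ge0}\frac{(\ga)_k}{k!}\tau^{-k}C'^{\,k}.
\end{gather*}
\end{prop}

\begin{proof}
Take $r=1$. Then $X=Y=0$, so that $\cE(A,\La,B)=1$. The only nonzero entries of $\wt X$ and $\wt Y$ are $\wt X(j,-1)=-C'^{\,j+1}$ and $\wt Y(-1,k)=-C^{k+1}$, for $j,k\ge0$. In the kernel \eqref{eq:G} for $\wt\La$, the upper right block at $(-1,-1)$ is $\Id$. The upper left block at $(-1,k-1)$ is $-\tau^{-k}(\ga)_k/k!$, and the lower right block at $(k-1,-1)$ is $-\tau^k(\de)_k/k!$, for $k\ge1$. Using $\det(\Id+MM')=\det(\Id+M'M)$ twice, we obtain
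\[
\cE(\wt A,\wt\La,\wt B)=\det\begin{pmatrix}F'&\Id\\-H&F\end{pmatrix}=\det(FF'+H),
\qquad H=\sum_{i\ge1}C^iFF'C'^{\,i}.\qedhere
\]
\end{proof}

For $1\times1$ matrices the determinant equals $(1-C\tau)^{-\de}(1-C'/\tau)^{-\ga}/(1-CC')$, in agreement with the classical Fisher--Hartwig constant.

\section{Positive symbols}\label{sec:positive}

For the weights of matrix-valued orthogonal polynomials there is a single term, and it never vanishes.

\begin{thm}\label{thm:positive}
Let $\phi$ be a Fisher--Hartwig symbol which is positive definite off its singular points. Assume that $A_\tau=B_\tau^*$ in \eqref{eq:local} and that $\de_j=\overline{\ga_j}$ for all $j$. Then there are $E>0$ and $\varepsilon>0$ such that
\[
D_n(\phi)=E\,\exp\Bigl(\frac n{2\pi}\int_0^{2\pi}\log\det\phi(e^{i\theta})\,d\theta\Bigr)\,n^{\sum_j|\ga_j|^2}\bigl(1+O(n^{-\varepsilon})\bigr).
\]
\end{thm}

\begin{proof}
Now $\La$ is positive. As in Lemma~\ref{lem:global}, near each singular point we have $\phi\oplus\Id=(B'_\tau)^*\La B'_\tau$. The matrix $V=\La^{1/2}B'_\tau(\phi\oplus\Id)^{-1/2}$ is unitary and smooth on a punctured neighbourhood of $\tau$. Continue $V$ as a smooth unitary function along the arcs between the singular points, and put $B=\La^{-1/2}V(\phi\oplus\Id)^{1/2}$. Multiplying the first row of $B$ by a power of $z$, we obtain a loop with $\phi\oplus\Id=B^*\La B$.

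All $\re\be_j$ vanish, and $\log\la_j$ has mean zero. Hence Theorem~\ref{thm:main} gives the formula, except that we must show $E\neq0$. By \eqref{eq:pure}, it suffices to bound $\log D_n(\phi)-\log D_n(\La)-2n\log|\mu(B)|$ uniformly in $n$.

Join $\Id$ to $B$ by a piecewise smooth path of loops $B_t$. Put $\phi_t=B_t^*\La B_t$ and $H=B_t^{-1}\partial_tB_t$, so that $\partial_t\phi_t=\phi_tH+H^*\phi_t$. We have
\[
T_n(\phi_tH)=T_n(\phi_t)T_n(H)+P_n\phi_t(\Id-P_n)HP_n
\]
and $\tr T_n(H)=n\,\partial_t\log\mu(B_t)$. Therefore
\begin{equation}\label{eq:derivative}
\partial_t\bigl(\log D_n(\phi_t)-2n\log|\mu(B_t)|\bigr)
=2\re\sum_{j\in I_n}\sum_{k\notin I_n}\tr\bigl(\Pi(j,k)H[k-j]\bigr),
\end{equation}
where $\Pi=T_n(\phi_t)^{-1}P_n\phi_t$ is the orthogonal projection in $L^2(\phi_t)$ onto the vector polynomials of degree less than $n$.

Each column of $\Pi$ is the projection of a monomial. It is thus a polynomial $f$ whose norm in $L^2(\phi_t)$ is bounded uniformly in $n$, $k$ and $t$. For a large integer $s$ and $Q(z)=\prod_j(1-z/\tau_j)^s$, the weight $\phi_t$ dominates a constant multiple of $|Q|^2\Id$. So $Qf$ is bounded in the unweighted $L^2$ norm. The Taylor coefficients of $1/Q$ grow polynomially, whence $f[j]=O(\jp j^p)$ for some fixed $p$. The same argument applies to the reversed polynomial. It follows that $\Pi(j,k)=O(d(j)^p)$, with $d(j)=\min(j+1,n-j)$.

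In \eqref{eq:derivative} we have $|k-j|\ge d(j)$, and $H$ is smooth. The double sum is therefore bounded uniformly in $n$ and $t$. Integration over $t$ completes the proof.
\end{proof}

\begin{cor}
Let $\phi$ be real-analytic and positive semidefinite, with $\det\phi\not\equiv0$. Let $2k_1,\dots,2k_m$ be the orders of all zeros of all its eigenvalue branches. If $s$ is real and $2sk_j>-1$ for all $j$, then
\[
D_n(\phi^s)\sim E(s)\,\exp\Bigl(\frac{ns}{2\pi}\int_0^{2\pi}\log\det\phi(e^{i\theta})\,d\theta\Bigr)\,n^{s^2(k_1^2+\dots+k_m^2)},\qquad E(s)>0.
\]
\end{cor}

\begin{proof}
By Rellich's theorem \cite[Ch.~II, \S6]{Kato}, $\phi$ is locally diagonalised by an analytic unitary matrix. Hence $\phi^s$ satisfies the assumptions of Theorem~\ref{thm:positive} with $\ga_j=\de_j=sk_j$. If $m=0$ or $s=0$, the symbol is smooth and positive, and \cite{W76} applies.
\end{proof}

The power of $n$ thus depends on how a zero of $\det\phi$ is shared among the eigenvalues. It cannot be read off from the scalar symbol $\det\phi$.

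\section{Limitations and discussion}\label{sec:discussion}

For $N=1$, Theorem~\ref{thm:main} gives another route to the asymptotic form established in \cite{E01} and \cite{DIK}, for smooth regular parts. Even there the passage to matrices is useful, since Lemma~\ref{lem:global} puts the singularities in different diagonal entries and so takes the place of a separation theorem.

We have assumed that the factors in \eqref{eq:local} are $C^\infty$. For pure jumps the hypotheses of \cite{BEV} require much less regularity, and they allow the derivatives to jump as well, so that result is not contained in ours. It would be good to have a common generalisation.

When all constants $E_\rho$ with $\rho\in\cR$ vanish, \eqref{eq:main} is only an upper bound. The same limitation is present in Widom's theorem and, for degenerate exponents, in the scalar theory. Proposition~\ref{prop:exact} is exact and Lemma~\ref{lem:kernel} comes from explicit quotients of gamma functions, so further terms should be accessible.

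Finally, we have not treated singularities $(1-\tau/z)^\de(1-z/\tau)^\ga$ with noncommuting matrices $\ga$ and $\de$. Proposition~\ref{prop:exact} holds for any integrable $\La$ with invertible sections. What is missing in that case is a replacement for the scalar polynomials $u_n$.

\end{document}
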